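# Quasi-Resonances of Penetrable Polygons and Polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** The solution operator of the Helmholtz transmission problem can grow superalgebraically through a sequence of real frequencies, called *quasi-resonances*. This is classical for smooth, strictly convex obstacles, and it has been expected not to happen for polyhedra. We show that it does happen. In two and three dimensions, and for any two distinct refractive indices, every polyhedron can be altered inside an arbitrarily small ball, without changing its topology, into a polyhedron whose solution operator exceeds $\exp(k^\gamma)$, for every $\gamma<1/2$, along a sequence of frequencies. The quasimodes avoid all corners, and are confined by interference between rays that split and recombine.

## 1 Introduction and statement of the main results

This paper constructs penetrable obstacles with finitely many flat faces that have quasi-resonances. §1.1 sets up the problem, and §1.2 recalls what is known and what has been expected for polyhedra. The results are in §1.3, and §1.4 describes the trapping mechanism behind them.

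### 1.1 The Helmholtz transmission problem

We follow the notation of Hiptmair, Moiola, and Spence [9]. Let $\Omega^-\subset\mathbb R^d$, $d=2,3$, be a bounded Lipschitz open set, with boundary $\Gamma$ and exterior $\Omega^+$. Given $n_i,n_o>0$, let $n:=n_i$ in $\Omega^-$ and $n:=n_o$ in $\Omega^+$. Let $\gamma_C^\pm$ be the Cauchy traces, and let $\mathcal H:=H^{1/2}(\Gamma)\times H^{-1/2}(\Gamma)$ carry the $k$-weighted norm of [9, §4.1].

For $k>0$ and $\mathbf f\in\mathcal H$, the problem
$$(\Delta+k^2n)v=0\ \text{ in }\Omega^-\cup\Omega^+,\qquad \gamma_C^-v=\gamma_C^+v+\mathbf f,\qquad v\text{ outgoing},\tag{1.1}$$
has a unique solution in $H^1_{\rm loc}(\mathbb R^d\setminus\Gamma)$ [13, Lemma 2.2]. The *solution operator* is $S_{io}\mathbf f:=\gamma_C^-v$. In terms of the Calderón projectors $P^\pm_{i/o}$ of the two media, the standard first- and second-kind boundary integral operators for (1.1) are
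$$A_{\rm I}:=P_o^--P_i^+\qquad\text{and}\qquad A_{\rm II}:=P_o^-+P_i^+.$$

A *polyhedron* (a polygon if $d=2$) is a bounded, connected Lipschitz open set whose boundary consists of finitely many flat faces. Its *corner set* $\Sigma$ is the set of points near which $\Gamma$ is not flat.

### 1.2 Quasi-resonances and the question for polyhedra

If $n_i<n_o$ and $\Omega^-$ is star-shaped with respect to a ball, then $\|S_{io}\|\lesssim k$; see [13] and [9, Lemma 4.5]. If $n_i>n_o$ and $\Omega^-$ is smooth with strictly positive curvature, then the whispering-gallery quasimodes of Popov and Vodev [14] make $\|S_{io}\|$ grow superalgebraically through a sequence of frequencies. The ball is treated in detail in [3]. For every Lipschitz obstacle, the growth is at most polynomial outside a set of frequencies of arbitrarily small measure [12].

The construction of [14] depends on curvature, as do the quasimodes attached to stable closed rays [1, 4, 15]. This leaves the question of whether flat faces can trap waves so strongly. In [9, Remark 1.5] it is suggested that polyhedra have no such quasi-resonances, because corners interrupt the rays that creep along the boundary.

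Other evidence points the same way. For a dielectric hexagon, Wiersig's computations and ray model [17] give resonance widths of order $1/k$, with the losses caused by the corners. Polynomial resolvent bounds hold for impenetrable nontrapping polygons [2] and for classes of impenetrable obstacles that trap between parallel walls [6]. Arbitrarily fast growth is known for impenetrable obstacles [5], but those examples are not Lipschitz.

### 1.3 Statement of the main results

#### 1.3.1 Quasimodes for polyhedra

**Theorem 1.1. (Polyhedra with quasi-resonances.)** *Let $d\in\{2,3\}$ and $n_i\ne n_o$, and let $\psi:(0,\infty)\to(0,\infty)$ satisfy $\psi(k)\to\infty$ as $k\to\infty$. Let $\Omega_0$ be a polyhedron and $B$ an open ball that meets $\partial\Omega_0$.*

*Then there is a polyhedron $\Omega^-$, equal to $\Omega_0$ outside $B$ and with $\overline{\Omega^-}$ homeomorphic to $\overline{\Omega_0}$, for which the following holds. There exist frequencies $k_j\to\infty$ and functions $u_j\in H^2(\mathbb R^d)$, supported in $B\setminus\Sigma$, such that*
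$$\|u_j\|_{L^2}=1,\qquad \|(\Delta+k_j^2n)u_j\|_{L^2}\le\exp\big(-\sqrt{k_j}/\psi(k_j)\big).\tag{1.2}$$

In particular, $\Omega^-$ can be a simple polygon, or a polyhedron homeomorphic to a ball. No minimum contrast is needed, and either index may be the larger one. The choice $\psi(k)=\log(2+k)$ gives errors smaller than $\exp(-k_j^\gamma)$ for every $\gamma<1/2$ and all large $j$.

#### 1.3.2 Consequences for the solution operator and for wave decay

**Corollary 1.2. (Blow-up of the solution operator.)** *In Theorem 1.1, $\Omega^-$ and $k_j$ can be chosen so that, at $k=k_j$, each of $S_{io}$, $A_{\rm I}^{-1}$, and $A_{\rm II}^{-1}$ has norm on $\mathcal H$ at least $\exp(\sqrt{k_j}/\psi(k_j))$.*

Hence the exceptional set of frequencies in [12] and [9, Theorem 4.8] cannot be dispensed with for polyhedra.

**Corollary 1.3. (Local decay is at best logarithmic.)** *Take $\psi(k)=\log(2+k)$ in Theorem 1.1. Let $V$ solve $n\partial_t^2V=\Delta V$ with $V(0)=V_0$ and $\partial_tV(0)=0$. There are no constants $s>2$ and $C$ such that*
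$$\|V(t)\|_{L^2(B)}\le C(\log t)^{-s}\|V_0\|_{H^1}$$
*for all $t\ge2$ and all $V_0\in H^1(\mathbb R^d)$ supported in $B$.*

All three results are proved in §6, using §§2–5.

**Remark 1.4. (Resonances.)** The transmission problem is a black-box scattering problem [12, Lemma 2.3]. For such problems, quasimodes with fixed compact support and $O(k^{-\infty})$ error produce a sequence of resonances that approaches the real axis superalgebraically [16]. This applies to the polyhedra of Theorem 1.1 with, e.g., $\psi(k)=\log(2+k)$.

**Remark 1.5. (Scope.)** Our polyhedra are not convex, and their quasimodes are not whispering-gallery modes. We do not decide whether a convex polyhedron can have quasi-resonances, nor whether the exponent $1/2$ is optimal. The examples form a residual subset of a finite-dimensional family; we make no claim about typical polyhedra.

### 1.4 The ideas behind the proof

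Flat faces do not focus rays, so a beam following a closed ray spreads until it reaches a corner. Three steps overcome this.

1. **Interference can replace curvature.** We split a beam at a flat interface and recombine it at another. Suppose that the beam is tilted by an angle of order $k^{-1/2}$. Because Snell's law is nonlinear, the relative phase of the two branches then varies by order one across a fixed lateral distance. The recombined beam acquires a position-dependent phase, as it would in a lens.

2. **The tilt can be sustained.** A tilted beam drifts sideways. Moving some faces by $O(k^{-1/2})$ cancels the drift, and produces quasimodes with error $e^{-c\sqrt k}$ for a polyhedron that depends on $k$.

3. **The dependence on $k$ can be removed.** We add a device that cuts the beam lengthwise and exchanges the two parts. One circuit then acts on the lateral position as a rotation of a circle. Step 2 applies near every rational rotation number, and Baire's theorem gives one polyhedron that works for infinitely many $k$.

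Several of the tools are borrowed. The treatment of a graph of rays through a unitary matrix comes from quantum graphs [11], and interference of recombining rays is central to [10]. Our lens is a variant of the all-pass interferometer of Gires and Tournois [7]. The expansion about a harmonic oscillator follows the Gaussian-beam tradition [1, 4, 15] and the semiclassical analysis of difference equations [8]. Baire arguments for polygonal billiards go back to [18].

## 2 Ray networks and round-trip multipliers

Let $m:=d-1$, $n_a:=\min\{n_i,n_o\}$, and $n_g:=\max\{n_i,n_o\}$. We call the corresponding media *air* and *glass*. The letters $C,c$ denote positive constants independent of $k$.

Fix a polyhedron. A *ray* $e$ is a directed segment that meets $\Gamma$ exactly at its two end points, neither of which lies in $\Sigma$. We write $o_e$, $\omega_e$, $\ell_e$, and $n_e$ for its starting point, unit direction, length, and value of $n$. A *frame* on $e$ is an injective linear map $E_e:\mathbb R^m\to\omega_e^\perp$. For small $\theta\in\mathbb R^m$, let
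$$\xi_e(\theta):=E_e\theta+\big(n_e-|E_e\theta|^2\big)^{1/2}\omega_e .$$
All such expressions are extended holomorphically to small complex arguments.

**Definition 2.1. (Network.)** A *network* is a finite set of framed rays with the following properties.

(N1) No ray arrives at the critical angle. At the end point of each ray $e$, a ray of the network starts in the reflected direction, and another starts in the refracted direction if that direction exists. We write $e\to f$ if $f$ is one of these rays.

(N2) For $e\to f$, define $T_{fe}$ near $0$ by Snell's law: $\xi_e(\theta)-\xi_f(T_{fe}(\theta))$ is normal to the face. Then
$$T_{fe}(\theta)=\theta+\tau_{fe}(\theta)+O(|\theta|^3),\qquad \tau_{fe}\text{ homogeneous quadratic}.$$

Let $k$ run through a sequence tending to infinity, and set
$$h:=k^{-1/2},\qquad \kappa:=k+\lambda,$$
with $\lambda\in\mathbb C$ small. We allow the plane of each face, with unit normal $\nu$, to be translated by $\sigma\nu$, where
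$$\sigma=h\sigma'+h^2\sigma''.\tag{2.1}$$
Here $\sigma'$ is fixed, while $\sigma''$ is bounded and may depend on $k$. The rays are always those of the undisplaced polyhedron.

Consider the plane wave $\Pi_e(x;p):=\exp\big(i\kappa\,\xi_e(hp)\cdot(x-o_e)\big)$ incident on the displaced plane at the end of $e$. The exact solution of this flat transmission problem contains, for each $e\to f$, the wave
$$c_{fe}(hp)\,e^{i\kappa S_{fe}(hp)}\,\Pi_f\big(x;T_{fe}(hp)/h\big).\tag{2.2}$$
Here $c_{fe}$ is the Fresnel coefficient, which is independent of $\kappa$, and
$$S_{fe}(\theta):=\ell_e\big(n_e-|E_e\theta|^2\big)^{1/2}+\sigma\,\nu\cdot\big(\xi_e(\theta)-\xi_f(T_{fe}(\theta))\big).$$
In the case of total reflection there is also an evanescent wave.

We superpose the waves $\Pi_e$ with densities $g_e(p)$. The outgoing waves reproduce these superpositions if
$$g_f(p)=\sum_{e\to f}\mu_{fe}(p,\lambda,h)\,g_e\big(p-h\,t_{fe}(p,h)\big).\tag{2.3}$$
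In this system, $p-ht_{fe}=T_{fe}^{-1}(hp)/h$, and $\mu_{fe}$ is the coefficient in (2.2) evaluated at that point, times the Jacobian.

We freeze the numbers $e^{ikS_{fe}(0)}$ and $\sigma''$, and then regard $h$ as an independent variable. Taylor expansion shows that $\mu_{fe}$ and $t_{fe}$ are holomorphic and bounded, uniformly in $k$, for $p$ in any fixed complex ball and $(\lambda,h)$ near $0$. Moreover, $t_{fe}(p,0)=\tau_{fe}(p)$.

The *symbol* of (2.3) is the matrix with entries $U_{fe}(y,p,\lambda):=\mu_{fe}(p,\lambda,0)e^{iy\cdot\tau_{fe}(p)}$ if $e\to f$, and zero otherwise. Explicitly,
$$U_{fe}=c_{fe}(0)\exp i\Big(kS_{fe}(0)+\lambda\sqrt{n_e}\,\ell_e-\frac{\ell_e|E_ep|^2}{2\sqrt{n_e}}+\sigma'\nu\cdot(E_e-E_f)p+y\cdot\tau_{fe}(p)\Big).\tag{2.4}$$
The variable $y\in\mathbb R^m$ is the lateral position of the beam.

Label one ray by $0$ and the set of all the others by $*$. The *round-trip multiplier* is
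$$\mathcal R:=U_{00}+U_{0*}(I-U_{**})^{-1}U_{*0}.$$

**Proposition 2.2. (From networks to quasimodes.)** *Suppose that, for some $p_0\in\mathbb R^m$, the following hold at $(y,p,\lambda)=(0,p_0,0)$ for all $k$ in the sequence.*

*(i) $\|(I-U_{**})^{-1}\|\le C$.*

*(ii) Near this point $\mathcal R=e^{i\Theta}$, and at this point*
$$\Theta=0,\qquad\nabla_{y,p}\Theta=0,\qquad|\partial_\lambda\Theta|\ge c,\qquad \nabla^2_{y,p}\Theta\ \text{ is real and }\le-cI.$$

*Let $\mathcal O$ be a neighbourhood of the union of the rays. Then there is $c'>0$ such that, for all large $k$ in the sequence, there exist a real $k'=k+O(h)$ and a nonzero $u\in H^2(\mathbb R^d)$, supported in $\mathcal O$, with*
$$\|(\Delta+k'^2n)u\|_{L^2}\le e^{-c'\sqrt k}\|u\|_{L^2}.$$
*Here $n$ is the coefficient of the displaced polyhedron.*

## 3 Proof of Proposition 2.2

### 3.1 Solving the system for the densities

Let $\varepsilon:=\sqrt h$ and $G_e(z):=g_e(p_0+\varepsilon z)$.

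**Lemma 3.1.** *For every sufficiently small $\eta>0$ and all large $k$, there exist $\lambda=O(h)$ and entire functions $g_e$ with the following properties, where $C,c$ are independent of $\eta$.*

*(a) $|g_e(p)|\le\exp\big(h^{-1}(C\eta^2-c|\operatorname{Re}p-p_0|^2+C|\operatorname{Im}p|^2)\big)$.*

*(b) The two sides of (2.3) differ by $O(e^{-\eta^2/h})$ for real $p$ with $|p-p_0|\le1$.*

*(c) $\int(1+|z|)|G_e|\,dz\le C$ for all $e$, and $\big|\int G_0\,dz\big|\ge c$.*

*Proof.* Let $H$ be the Weyl quantisation of the positive-definite quadratic form with matrix $-\frac12\nabla^2_{y,p}\Theta$, under $y\mapsto i\partial_z$ and $p-p_0\mapsto z$. Its normalised ground state $\Phi$ is a complex Gaussian; let $E$ be the corresponding eigenvalue. Let $K$ equal $(H-E)^{-1}$ on $\Phi^\perp$ and $0$ on $\Phi$. Let $\mathcal V_N$ be the space of products of $\Phi$ with polynomials of degree at most $N$.

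By Williamson's normal form, $H-E$ is a positive combination of $m$ number operators. The space $\mathcal V_N$ is spanned by the Hermite states of level at most $N$, and is invariant under $K$. If $L$ is a product of $a$ factors from $z_j,\partial_{z_j}$ and $f\in\mathcal V_N$, then
$$\|Lf\|\le C^a(N+a)^{a/2}\|f\|,\qquad \|KLf\|+|\langle Lf,\Phi\rangle|\le C^{a+1}(N+a)^{(a-2)_+/2}\|f\|.\tag{3.1}$$
The second bound holds because $K$, and the projection onto $\Phi$, remain bounded when composed with two such factors.

The Hermite states $\Phi_\alpha$ have a generating function $\sum_\alpha t^\alpha\Phi_\alpha/\sqrt{\alpha!}=\Phi(z)\exp O(|t||z|+|t|^2)$. Cauchy's estimate with $|t_j|=\sqrt{\alpha_j}$ therefore gives
$$|f(z)|\le C^{N+1}e^{-c|\operatorname{Re}z|^2+C|\operatorname{Im}z|^2}\|f\|\qquad\text{for }f\in\mathcal V_N,\ z\in\mathbb C^m.\tag{3.2}$$
All constants are uniform in $k$, since the Hessians lie in a compact set of negative-definite matrices.

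*Step 1: reduce to a scalar equation.* Consider words in the letters $Z_j:=\varepsilon z_j$ and $Y_j:=i\varepsilon\partial_{z_j}$, of weight one, and $h,\lambda$, of weight two. Call a series of words *admissible* if the moduli of its coefficients of weight $w$ sum to at most $C^{w+1}$. Admissible series form an algebra. By the Neumann series, a matrix of them with invertible constant term has an admissible inverse.

By Taylor's formula, (2.3) reads $G=\mathcal UG$, where
$$\mathcal U_{fe}=\sum_\alpha\mu_{fe}\frac{(it_{fe})^\alpha}{\alpha!}Y^\alpha$$
and $\mu_{fe},t_{fe}$ are evaluated at $p=p_0+Z$. These series are admissible. By (i), the system is formally equivalent to
$$G_*=(I-\mathcal U_{**})^{-1}\mathcal U_{*0}G_0,\qquad \widehat{\mathcal R}G_0=G_0,\tag{3.3}$$
with $\widehat{\mathcal R}:=\mathcal U_{00}+\mathcal U_{0*}(I-\mathcal U_{**})^{-1}\mathcal U_{*0}$ admissible.

Letting the letters commute and setting $h=0$ turns $\widehat{\mathcal R}$ into the Taylor series of $\mathcal R$. Since $[Y_j,Z_l]=ih\delta_{jl}$, this determines the part of $\widehat{\mathcal R}$ of weight at most two, up to a bounded multiple of $h$. With $\lambda=\varepsilon^2\Lambda$, hypothesis (ii) gives
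$$\widehat{\mathcal R}-1=i\varepsilon^2\big((\partial_\lambda\Theta)\Lambda+c_1-H+\mathcal N\big).$$
Here $|c_1|\le C$, and $\varepsilon^2\mathcal N$ is admissible and contains only words of weight at least three.

Put $\Lambda':=(\partial_\lambda\Theta)\Lambda+c_1-E$ and $G_0=\Phi+f$ with $f\perp\Phi$. The scalar equation becomes
$$\Lambda'=-\langle\mathcal N(\Phi+f),\Phi\rangle,\qquad f=K\big(\Lambda'f+\mathcal N(\Phi+f)\big).\tag{3.4}$$
Since $\mathcal N$ raises the order in $\varepsilon$, recursion gives a unique solution $(f,\Lambda')$ in formal power series without constant term.

*Step 2: bound the coefficients.* Fix $N\ge1$ and work modulo $\varepsilon^{N+1}$. Consider series $\sum_{l\le N}\varepsilon^lf^{(l)}$ with $f^{(l)}\in\mathcal V_{3l}$, and give them the norm
$$\sum_{l\le N}(\delta/\sqrt N)^l\|f^{(l)}\|,$$
where $\delta$ is small. Scalar series carry the analogous norm.

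A word of weight $w\ge3$ that contains $a$ letters $Y,Z$ contributes to $\mathcal N$ a term $\varepsilon^{w-2}\Lambda^{a'}L$, with $L$ as in (3.1) and $a,a'\le w$. This term preserves our space, because $a\le3(w-2)$. Suppose that $\Lambda'$ has norm at most one. Then, by (3.1), the composition of this term with $K$, or with $\langle\cdot,\Phi\rangle$, has norm at most
$$C^w(\delta/\sqrt N)^{w-2}N^{(a-2)_+/2}\le C^w\delta^{w-2}.$$
Its Lipschitz constant with respect to $\Lambda'$ obeys a bound of the same form.

We sum over words. On the ball of radius $\sqrt\delta$, the right-hand sides of (3.4) have norm $O(\delta)$ and Lipschitz constant $O(\sqrt\delta)$. For a small $\delta$, independent of $N$ and $k$, they define a contraction of that ball. Any word of weight $w$ has norm at most $(C\delta)^w$, so (3.3) then bounds $G_*$ as well. The formal solution therefore satisfies $G_e^{(l)}\in\mathcal V_{3l}$ and
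$$\sum_{l\le N}(\delta/\sqrt N)^l\big(\|G^{(l)}\|+|\Lambda^{(l)}|\big)\le C\qquad\text{for all }N\ge1.\tag{3.5}$$

*Step 3: truncate.* Let $N:=\lceil\eta^2/h\rceil$, so that $\sqrt h\le2\eta/\sqrt N$. Define $G$ and $\Lambda$ by summing their series up to order $N$. By (3.2) and (3.5), for all complex $\varepsilon$ with $|\varepsilon|\le\delta/\sqrt N$,
$$|\lambda|\le C|\varepsilon|^2,\qquad|G(z)|\le C^Ne^{-c|\operatorname{Re}z|^2+C|\operatorname{Im}z|^2}.\tag{3.6}$$
Taking $\varepsilon=\sqrt h$ gives (a).

For a large constant $M$, (3.6) makes both sides of (2.3) $O(e^{-N})$ when $z$ is real, $|z|\ge M\sqrt N$, and $|p-p_0|\le1$. For real $z$ with $|z|\le M\sqrt N$, consider the difference of the two sides as a function of $\varepsilon$. It is holomorphic and bounded by $C^N$ on the disc $|\varepsilon|\le\delta'/\sqrt N$, where $\delta':=\min\{\delta,1/M\}$, and it vanishes to order $N+1$ at $0$. By the Schwarz lemma, its modulus at $\varepsilon=\sqrt h$ is at most $C^N(2\eta/\delta')^{N+1}$. This is at most $e^{-N}$ for small $\eta$, which proves (b).

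Finally, (3.5) with $N$ replaced by $l$ gives $\|G^{(l)}\|\le(C\sqrt l)^l$ for $l\ge1$. By (3.2), the terms of positive order contribute at most $\sum_{1\le l\le N}(C\varepsilon\sqrt l)^l=O(\varepsilon)$ to the integrals in (c). Since $G_0^{(0)}=\Phi$ and $|\int\Phi|\ge c$, (c) follows. ∎

### 3.2 From densities to a quasimode

*Proof of Proposition 2.2.* Call a function *negligible* on a set if it and its first two derivatives are $O(e^{-c/h})$ there (on each side of the relevant face). Let
$$u_e(x):=\varepsilon^{-m}\int_{|p-p_0|<1}g_e(p)\,\Pi_e(x;p)\,dp.$$

*Step 1: localise the beams.* Put $y=E_e^T(x-o_e)$. For bounded $x$ and bounded complex $p$, we have $|\Pi_e|\le Ce^{-y\cdot\operatorname{Im}p/h}$. Shift the domain of integration by $i\eta_1y/|y|$. By Stokes' theorem and Lemma 3.1(a), up to powers of $h$,
$$|u_e(x)|\lesssim e^{(C\eta^2+C\eta_1^2-\eta_1|y|)/h}+e^{(C\eta^2+C\eta_1^2-c)/h}.$$
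Given any fixed distance, we choose first $\eta_1$ and then $\eta$ small. Then $u_e$ is negligible at bounded points beyond that distance from the line containing $e$.

For each end point $v$ of a ray, let $w_v$ be the sum, over the rays $e$ ending at $v$, of the corresponding superpositions of exact solutions for the displaced plane at $v$. Then $w_v\in H^2_{\rm loc}$, and $w_v$ solves the flat transmission problem at frequency $\kappa$.

The same contour shift localises each reflected or refracted part of $w_v$ near its own half-line. An evanescent part is negligible away from $v$: it decays like $e^{-ck\,\mathrm{dist}}$ in the normal direction, and along the plane it has the same phase as the incident wave. By Lemma 3.1(a) and (b), the outgoing parts along a ray $f$ sum to $u_f$ up to a negligible error.

*Step 2: glue.* Choose $\chi_v\in C_c^\infty(\mathcal O)$, independent of $k$, supported in a thin neighbourhood of the segments of the network that meet at $v$. For each such segment $[v,v']$ we require:

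- $\chi_v=1$ near the closed third of the segment containing $v$;
- $\chi_v=0$ near the closed third containing $v'$;
- $\chi_v+\chi_{v'}=1$ near the middle third.

For large $k$, the coefficient $n$ agrees on $\operatorname{supp}\chi_v$ with that of the flat problem at $v$. Hence $u:=\sum_v\chi_vw_v$ belongs to $H^2$, and
$$(\Delta+\kappa^2n)u=\sum_v[\Delta,\chi_v]w_v.$$

Take $\eta$ small relative to these cut-offs. By (N1) and Step 1, $w_v$ is negligible on $\operatorname{supp}\nabla\chi_v$, except near the middle thirds. Near the middle third of $[v,v']$, both $w_v$ and $w_{v'}$ equal the sum of the $u_e$ carried by that segment, up to negligible errors. The two commutators therefore cancel, and
$$\|(\Delta+\kappa^2n)u\|_{L^2}=O(e^{-c/h}).$$

*Step 3: bound the norm from below and make the frequency real.* Choose a point $x^*$ in the middle third of ray $0$ that lies on no other segment. We may assume that the cut-offs of all vertices other than the two ends of this ray vanish near $x^*$. Near $x^*$, the function $u$ is the sum of $u_0$, possibly a beam on the reversed ray, and a negligible error.

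Apply $\omega_0\cdot\nabla+ik\sqrt{n(x^*)}$ to $u$. By Lemma 3.1(c), the reversed beam contributes $O(1)$, while $u_0$ contributes at least $ck$ in modulus at $x^*$. Also $|\partial^\alpha u|\le Ck^{|\alpha|}$ near $x^*$ for $|\alpha|\le2$. Thus $|u|\ge c$ on a ball of radius $c/k$, and $\|u\|_{L^2}\ge ck^{-d/2}$.

Since $u$ has compact support,
$$|\operatorname{Im}\kappa^2|\int n|u|^2\le\|(\Delta+\kappa^2n)u\|\,\|u\|.$$
So $\operatorname{Im}\kappa^2$ is exponentially small, and $k':=(\operatorname{Re}\kappa^2)^{1/2}$ has the required properties. ∎

## 4 A family of polyhedra

### 4.1 Mirrors and adjusters

Consider a planar polygonal path in glass whose turning angles are nonzero and less than $2\arccos\sqrt{n_a/n_g}$. At each vertex, place a small triangle of air with one side passing through the vertex, oriented so as to reflect the path. When $d=3$, thicken the triangle to a prism. All these reflections are total, and we call the triangles *mirrors*. We transport frames by the reflections, so that $T_{fe}$ is the identity at a mirror.

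A line parallel to the path has lateral coordinate $y=E^T(x-o)$, where $o$ is a point of the relevant segment and $E$ is its frame. Translating the reflecting side of a mirror by $\sigma\nu$ has two effects. It changes $y$ by the *shift* $-2\sigma E^T\nu$, and it changes the optical length by the *delay* $2\sigma\sqrt{n_g}\,\omega\cdot\nu$. Here $\omega$ and $E$ belong to the incoming segment.

For two mirrors with different turning angles, the vectors (in-plane shift, delay) are linearly independent. Such a pair can therefore realise any small in-plane shift together with any small delay; we call it an *adjuster*. By (2.4), changing the shift of an adjuster by $h\beta$ and its delay by $D=O(h^2)$ multiplies the symbol along the path by
$$e^{i(kD-\beta\cdot p)}.\tag{4.1}$$

Within a connected open planar region, such a path can join any given initial point and direction to any given final point and direction. To see this, inscribe a fine polygon in a smooth curve and perturb it. We can also arrange that the number of mirrors is even and that the path contains an adjuster. Paths are allowed to cross.

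### 4.2 The skeleton

Use coordinates $(x_0,\dots,x_m)$, with basis $\mathbf e_0,\dots,\mathbf e_m$. The *main path* is a closed path through $m$ modules. Module $j$ lies in the $(x_0,x_j)$-plane, in the strip $j-1\le x_0\le j$. The main path enters it at $(j-1)\mathbf e_0$ and leaves it at $j\mathbf e_0$, both times in the direction $\mathbf e_0$. In between, it passes the following three devices.

**The lens.** This is a square of air, thickened when $d=3$, of the same size in every module. The midpoints $v_1,\dots,v_4$ of its sides are joined cyclically by four air rays, with angle of incidence $\phi_a=\pi/4$. The main path is reflected from the outside of the square at $v_1,\dots,v_4$, in this order. At each $v_r$ it arrives in the direction that refracts into the air ray leaving $v_r$. Its angle of incidence $\phi_g$ thus satisfies $\sqrt{n_g}\sin\phi_g=\sqrt{n_a}\sin\phi_a$. Each of the three glass paths from $v_r$ to $v_{r+1}$ has an even number of mirrors and contains an adjuster.

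**The exchanger.** Take two points $x',x''$, in this order, on a straight piece of the main path. A *bypass* leaves the main path at $x'$ by a mirror reflection towards $y_j>0$. It reaches $x''$ from the side $y_j<0$, and a mirror there returns it to the main path. The bypass has an even number of mirrors and contains an adjuster.

**The final adjuster.** This follows the exchanger on the main path.

Each module has an even total number of reflections along the main path. We close the main path by a *return path* in the $(x_0,x_1)$-plane that goes around the modules, has an even number of mirrors, and contains an adjuster.

We choose all paths in general position. No two segments overlap, no vertex lies on a segment other than as prescribed, and glass segments meet the squares only at the points $v_r$. We call the resulting figure the *skeleton*. Start with the frame $(\mathbf e_1,\dots,\mathbf e_m)$ at the origin and transport it by reflection. The parity conditions make this consistent around the main path and along the bypasses.

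**Lemma 4.1. (Rays in a lens.)** *The air rays of lens $j$ have frames for which (N2) holds at each $v_r$, with*
$$\tau_{fe}(\theta)=\begin{cases}0&\text{for reflection},\\ (-1)^rQ_j(\theta)\,\mathbf e_j&\text{from glass to air},\\ -(-1)^rQ_j(\theta)\,\mathbf e_j&\text{from air to glass},\end{cases}$$
*where $Q_j$ is a definite quadratic form on $\mathbb R^m$.*

*The rays parallel to those of the lens, with a common small lateral coordinate $y$, meet the square in the same pattern. The total length $\ell_\square$ of the four air rays is independent of $y$. So is the difference in optical length between the glass and air paths from side $r$ to side $r+1$.*

*Proof.* Let $J$ be rotation by $\pi/2$ in the plane of the module. On a glass segment, the in-plane frame vector is $\pm J\omega$, and the sign changes at each reflection. By the parity condition, the signs of the glass rays arriving at $v_1,\dots,v_4$ alternate.

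Give the air ray leaving $v_r$ the vector $\pm\beta_0J\omega$, where $\beta_0:=\cos\phi_g/\cos\phi_a>1$ and the sign is that of the glass ray arriving at $v_r$. When $d=3$, the other frame vector is unchanged. The in-plane frame vectors of all four rays at $v_r$ then have the same component $s\cos\phi_g$ along the side, oriented in the direction of travel. The sign $s$ alternates with $r$. Reflections have $T_{fe}=\mathrm{id}$.

Write $\theta_\perp$ for the out-of-plane component of $\theta$, which is conserved and is absent when $d=2$. Snell's law from glass to air reads
$$s\theta_j\cos\phi_g+(n_g-|\theta|^2)^{1/2}\sin\phi_g=s\theta_j'\cos\phi_g+(n_a-\beta_0^2\theta_j'^2-\theta_\perp^2)^{1/2}\sin\phi_a.$$
Hence
$$\theta_j'-\theta_j=\frac{s\sqrt{n_a}\sin\phi_a}{2\cos\phi_g}\left(\frac{\beta_0^2\theta_j^2+\theta_\perp^2}{n_a}-\frac{\theta_j^2+\theta_\perp^2}{n_g}\right)+O(|\theta|^3).$$
The form in brackets is positive definite, which proves the first assertion.

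Since the frames at $v_r$ have equal tangential components, the four parallel rays with coordinate $y$ meet side $r$ at one point $v_r+\Delta_r$. By Fermat's principle, the optical length of either path from side $r$ to side $r+1$ changes by $\xi_{r+1}\cdot\Delta_{r+1}-\xi_r\cdot\Delta_r$. Here $\xi_r$ is the tangential part of $\xi_e(0)$ at $v_r$, which is the same in glass and in air. The changes cancel in the differences, and telescope around the air cycle. ∎

### 4.3 The polyhedra

Take a smaller ball in $B$, centred on a face of $\Omega_0$ and cut by that face into a glass half and an air half. Move and shrink the skeleton so that it lies in the glass half; we keep the same notation.

Insert the squares and the mirrors, with the mirrors small enough to obstruct no other part of the skeleton. The mirrors at $x'$ and $x''$ are *knife edges*. The first has a vertex at $x'$ and otherwise lies in $y_j>0$. The second has a vertex at $x''$ and otherwise lies in $y_j<0$. In each case the reflecting side ends at that vertex.

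Next, join these pieces of air to one another and to the face of $\Omega_0$, in the pattern of a tree. We use disjoint polygonal arcs in the glass half, with small nonzero turning angles. The arcs are attached perpendicularly, away from the skeleton, to faces that will not be moved.

When $d=3$, the arcs can be chosen to avoid the skeleton. When $d=2$, we let them cross it finitely often, at right angles and away from its vertices and self-crossings, with at most one crossing on each straight piece of an arc. Thicken the arcs to mitred channels of air of width $\varsigma$. A place where a channel crosses the skeleton is called a *slot*. The width $\varsigma$ is fixed in §5.3, and depends only on the choices made so far.

The added air forms a piecewise-linear ball attached to $\partial\Omega_0$ along a $(d-1)$-dimensional disc. Remove it from $\Omega_0$ if $n_i>n_o$, and add it to $\Omega_0$ if $n_i<n_o$. The result is a Lipschitz polyhedron whose closure is homeomorphic to $\overline{\Omega_0}$.

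Finally, fix $\delta>0$ much smaller than $\varsigma$ and all the other lengths. In module $j$, move the tip of the first knife edge to $y_j=\delta$ by translating its two adjacent sides. Let $\mathcal P$ be the open box of the following parameters:

- numbers $a_j\in(\delta/2,\delta)$, for $j=1,\dots,m$;
- the delays of the three adjusters in each lens and of the adjuster on the return path, all in $(-\delta,\delta)$;
- when $d=2$, the displacement of one wall of each slot, in $(-\delta,\delta)$.

For $\mathfrak p\in\mathcal P$, set the adjusters of module $j$ so that the total shift along the bypass is $-(\delta+a_j)$ and the shift of the final adjuster is $a_j$. All other shifts and delays of adjusters are zero. This defines a polyhedron $\Omega_{\mathfrak p}$. The positions of its faces depend affinely on $\mathfrak p$, and are within $O(\delta)$ of their original positions.

### 4.4 Closed networks

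Start a trajectory at $x_0=0$, parallel to the main path, with $0<y_j<\delta+a_j$ and $y_j\ne\delta$ for all $j$. For small $\delta$, it follows the skeleton without meeting any other face. If $y_j<\delta$, it misses both knife edges of module $j$. If $y_j>\delta$, it takes the bypass and returns with $y_j\in(-a_j,0)$. After the final adjuster it has been moved by $a_j$ in the first case, and by $-\delta$ in the second. One circuit therefore acts by
$$y_j\mapsto y_j+a_j\pmod{\delta+a_j},\qquad j=1,\dots,m.\tag{4.2}$$

Suppose that every $a_j/\delta$ is rational. Then (4.2) has a periodic orbit on which no $y_j$ equals $0$ or $\delta$. Let $q$ be its minimal period. Take the rays of these $q$ circuits, together with four air rays for each passage through a lens, and call them the *forward rays*. Let ray $0$ be the one that passes the starting point.

When $d=3$, the forward rays form a network, by Lemma 4.1. When $d=2$, the slots also reflect at normal incidence, so we add the reversal $\bar e$ of every forward ray $e$, with the same frame. Frames are kept unchanged across a slot, so that $T_{fe}=\mathrm{id}$ at its walls. Elsewhere, $T_{\bar e\bar f}(\theta)=-T_{fe}^{-1}(-\theta)$. Thus we again obtain a network, and $\tau_{\bar e\bar f}=\tau_{fe}$.

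## 5 The round-trip multiplier of these networks

**Proposition 5.1.** *Let $\varsigma$ be sufficiently small, and let $\mathfrak p^0\in\mathcal P$ have every $a_j/\delta$ rational. Then there exist $p_0$, a sequence $k\to\infty$, and parameters $\mathfrak p(k)\to\mathfrak p^0$ with the following property. The polyhedra $\Omega_{\mathfrak p(k)}$ are displacements of $\Omega_{\mathfrak p^0}$ of the form (2.1), and the network of §4.4 satisfies the hypotheses of Proposition 2.2.*

The proof occupies §§5.1–5.3. Throughout, we rescale the amplitudes on air rays by constants so that they measure normal flux. This conjugates $U$ by a fixed diagonal matrix and does not affect the hypotheses. At each partial reflection, the Fresnel matrix, in the order (air, glass), becomes
$$\mathsf C=\begin{pmatrix}\mathsf r&\mathsf t\\ \mathsf t&-\mathsf r\end{pmatrix},\qquad \mathsf r=\frac{\xi_a^\nu-\xi_g^\nu}{\xi_a^\nu+\xi_g^\nu},\qquad \mathsf t=\frac{2\sqrt{\xi_a^\nu\xi_g^\nu}}{\xi_a^\nu+\xi_g^\nu},$$
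where $\xi^\nu_{a/g}>0$ are the sizes of the normal components of $\xi_e(0)$. We have $\mathsf r^2+\mathsf t^2=1$ and $\mathsf r\mathsf t\ne0$.

For real arguments, the remaining factors in (2.4) multiply the rows and columns of these blocks by numbers of modulus one. Total reflections also have modulus one. Hence $U$ is unitary and $|\mathcal R|=1$ for real arguments.

### 5.1 The multiplier of one lens

Let $\phi\in\mathbb R^7$. Suppose that the air ray leaving $v_r$ multiplies amplitudes by $\alpha_r=e^{i\phi_r}$, for $r\le4$. Suppose also that the glass path from $v_r$ to $v_{r+1}$ multiplies them by $\gamma_r=e^{i\phi_{4+r}}$, for $r\le3$. Set
$$A:=\alpha_1\alpha_2\alpha_3\alpha_4,\qquad\zeta_r:=\gamma_r/\alpha_r,\qquad\mathbf s:=(-1,1,-1,1,0,0,0).$$

**Lemma 5.2.** *There is $\phi^*\in\mathbb R^7$ near which the ratio of the glass amplitude leaving $v_4$ to that arriving at $v_1$ is $e^{iF(\phi)}$, where*
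$$F(\phi)=\pi+\sum_r\phi_r-2\arg(1-W).$$
*Here $W$ depends only on $A,\zeta_1,\zeta_2,\zeta_3$, and $|W|<1$. Moreover, $\partial_rF\ge0$ for all $r$, and*
$$\partial_{\mathbf s}F(\phi^*)=0,\qquad\partial_{\mathbf s}^2F(\phi^*)<0.$$

*Proof.* The amplitudes arriving at $v_1$ are mapped to those leaving $v_4$ by the unitary matrix
$$M=\mathsf C\operatorname{diag}(\alpha_3,\gamma_3)\,\mathsf C\operatorname{diag}(\alpha_2,\gamma_2)\,\mathsf C\operatorname{diag}(\alpha_1,\gamma_1)\,\mathsf C.$$
The outgoing air amplitude returns to $v_1$ with the factor $\alpha_4$. Put $W:=\alpha_4M_{aa}$. If $W\neq1$, then, since $M_{gg}=\overline{M_{aa}}\det M$, the required ratio is
$$M_{gg}+\frac{\alpha_4M_{ga}M_{ag}}{1-W}=-\alpha_4\det M\,\frac{1-\overline W}{1-W}.$$
This gives the formula for $F$. Multiplying out the matrices,
$$W=A\big[\mathsf r^4+\mathsf r^2\mathsf t^2(\zeta_1+\zeta_2+\zeta_3-\zeta_1\zeta_2-\zeta_2\zeta_3+\zeta_1\zeta_2\zeta_3)+\mathsf t^4\zeta_1\zeta_3\big].$$

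Let $g\in\mathbb C^7$ be the internal amplitudes produced by a unit input. Then $\mathsf V(\phi)(1,g)=(e^{iF},g)$, where $\mathsf V(\phi)$ is a constant unitary matrix times $\operatorname{diag}(1,e^{i\phi_1},\dots,e^{i\phi_7})$. Differentiate in $\phi_r$ and take the inner product with $(e^{iF},g)$. This yields $\partial_rF=|g_r|^2\ge0$.

Now take $\zeta_1=\zeta_3=e^{iX}$ and $\zeta_2=e^{-iX}$. Increasing $X$ with $A$ fixed corresponds to moving $\phi$ in the direction $\mathbf s$. We have $W=A\,\Xi(X)$, where
$$\Xi(X)=\mathsf t^4e^{2iX}+3\mathsf r^2\mathsf t^2e^{iX}+\mathsf r^4-2\mathsf r^2\mathsf t^2+\mathsf r^2\mathsf t^2e^{-iX}.$$
By unitarity $|\Xi|\le1$, and $|\Xi|^2$ is a nonconstant trigonometric polynomial. The trigonometric polynomial $\operatorname{Im}(\Xi''\overline{\Xi'})$ has mean $8\mathsf t^8+8\mathsf r^4\mathsf t^4>0$. So there is $X^*$ at which $|\Xi|<1$ and $\operatorname{Im}(\Xi''/\Xi')>0$.

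Choose $s<0$ such that $|\Xi+s\Xi'|=1$ at $X^*$, and define $A^*$ by $\overline{A^*}=\Xi+s\Xi'$. At $A=A^*$ and $X=X^*$,
$$\partial_{\mathbf s}F=2\operatorname{Im}\frac{\Xi'}{\overline{A^*}-\Xi}=0,\qquad\partial_{\mathbf s}^2F=\frac2s\operatorname{Im}\frac{\Xi''}{\Xi'}<0.$$
Any $\phi^*$ with these values of $A$ and $\zeta_r$ has the required properties. ∎

### 5.2 The forward network

Let $p_0:=\rho\,\mathbf e_1$, with $\rho>0$ to be chosen small. Let $k$ run through the arithmetic progression on which
$$\exp(ik\sqrt{n_a}\,\ell_\square)=A^*.$$

When $d=2$, we first eliminate the two air rays in each passage through a slot. If the slot has width $\ell$, its transmission and reflection coefficients are
$$\frac{\mathsf t_0^2e^{i\vartheta}}{1-\mathsf r_0^2e^{2i\vartheta}}\qquad\text{and}\qquad-\frac{\mathsf r_0(1-e^{2i\vartheta})}{1-\mathsf r_0^2e^{2i\vartheta}},$$
up to constant phases from the displaced wall. Here $\mathsf r_0,\mathsf t_0$ are the values of $\mathsf r,\mathsf t$ at normal incidence, and $\vartheta$ is the phase of one crossing. Moving one wall by $O(h^2)$, we arrange that, modulo $2\pi$,
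$$\vartheta=\ell\Big(\lambda\sqrt{n_a}-\frac{p^2-p_0^2}{2\sqrt{n_a}}\Big).\tag{5.1}$$
The two coefficients are then
$$\exp\Big(i\,\frac{1+\mathsf r_0^2}{1-\mathsf r_0^2}\,\vartheta\Big)+O(\vartheta^2)\qquad\text{and}\qquad O(\vartheta).\tag{5.2}$$

Let $U_+$ be the matrix on the forward rays obtained by dropping both error terms in (5.2). In $U_+$, a slot acts like a ray of positive length, together with a constant phase. When $d=3$, let $U_+:=U$. Denote the round-trip multiplier of $U_+$ by $e^{i\Theta_+}$.

We make three further adjustments of the parameters.

- *Lens delays.* By Lemma 4.1, the constant parts of $A$ and $\zeta_r$ are the same on all $q$ passages through lens $j$, and that of $A$ is $A^*$. Given a small $X_j$, we change the three delays by $O(h^2)$ so that the constant parts of the $\zeta_r$ are those of $\phi^*+X_j\mathbf s$.

- *Shifts.* We replace $a_j$ by $a_j+h\beta_j$. This changes the total shift over $q$ circuits by $hq_j\beta_j\mathbf e_j$, where $q_j\ge1$ is the number of circuits that miss bypass $j$. By (4.1), we can thus add any prescribed linear function $b\cdot p$ to $\Theta_+$.

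- *Return delay.* Changing this delay by $O(h^2)$ adds any prescribed constant to $\Theta_+$, modulo $2\pi$.

By Lemma 4.1, the terms $y\cdot\tau_{fe}(p)$ in lens $j$ amount to a phase $2(-1)^ry_jQ_j(p)$ on the air ray leaving $v_r$. Multiplying the factors along the main path, we obtain from (2.4) and Lemma 5.2 that
$$\Theta_+=\varphi+b\cdot p+\lambda L_0-B_0(p)+\sum_{l=1}^q\sum_{j=1}^mF\Big(\phi^*+\big(X_j+2y_jQ_j(p)\big)\mathbf s+\lambda\mathbf L^{lj}-\mathbf B^{lj}(p)\Big).\tag{5.3}$$

The constants $\varphi$, $b$, and $X_j$ are at our disposal. The number $L_0$ and the entries of $\mathbf L^{lj}$ are positive. The function $B_0$ and the entries of $\mathbf B^{lj}$ are positive-definite quadratic forms. None of $L_0,\mathbf L^{lj},B_0,\mathbf B^{lj}$ depends on $k$ or $\rho$. The return path alone gives
$$B_0(p)\ge c_0q|p|^2,$$
where $c_0>0$ depends only on the skeleton.

Let $\phi^{lj}:=\phi^*+X_j\mathbf s-\mathbf B^{lj}(p_0)$. By Lemma 5.2 and the implicit function theorem, for small $\rho$ there are $X_j=O(\rho^2)$ such that
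$$\sum_l\partial_{\mathbf s}F(\phi^{lj})=0\qquad\text{for each }j.\tag{5.4}$$
This says that $\nabla_y\Theta_+=0$ at $(0,p_0,0)$. Choose $b$ so that $\nabla_p\Theta_+=0$ at that point, and $\varphi$ so that $\Theta_+=0$ there. Since $\partial_rF\ge0$,
$$\partial_\lambda\Theta_+\ge L_0,\qquad 2c_0q\rho^2\le b\cdot p_0\le C\rho^2.\tag{5.5}$$

Differentiating (5.3) twice at $(0,p_0,0)$, and using (5.4), we find
$$\begin{aligned}
\partial_{y_j}\partial_{y_{j'}}\Theta_+&=4q\,Q_j(p_0)^2\big(\partial_{\mathbf s}^2F(\phi^*)+O(\rho^2)\big)\,\delta_{jj'},\\
\nabla_y\nabla_p\Theta_+&=O(\rho^3),\\
\nabla_p^2\Theta_+&=-\nabla^2B_0-\sum_{l,j,r}\partial_rF(\phi^{lj})\,\nabla^2B^{lj}_r+O(\rho^2).
\end{aligned}$$
Hence, for small $\rho$,
$$\nabla_y^2\Theta_+\le-c\rho^4I,\qquad|\nabla_y\nabla_p\Theta_+|\le C\rho^3,\qquad\nabla_p^2\Theta_+\le-\tfrac32c_0qI.\tag{5.6}$$
Here $c,C$ depend on the network but not on $\rho$ or $k$. The mixed block enters the Schur complement at order $\rho^6$, so the full Hessian is negative definite for small $\rho$.

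With ray $0$ removed, the forward network is a chain of lens passages. Solving for the amplitudes inside one passage requires only division by $1-W$, and passing through it multiplies the main amplitude by a number of modulus one. Consequently, at $(0,p_0,0)$ and for small $\rho$,
$$\text{every entry of }(I-U_{+,**})^{-1}\text{ is bounded by a constant depending only on }\phi^*.\tag{5.7}$$
This proves Proposition 5.1 when $d=3$.

### 5.3 The reflections at the slots when $d=2$

In this subsection, $C_0$ denotes constants that depend only on $n_a$, $n_g$, $\phi^*$, the skeleton, and the number of slots. In particular, $C_0$ is independent of $\varsigma$, $\delta$, $\mathfrak p^0$, and $q$. We still take $\rho$ small depending on the network, with $q\rho^2\le1$.

After the air rays in the slots have been eliminated, the symbol on the forward and reversed rays is
$$\begin{pmatrix}U_++V_{++}&V_{+-}\\V_{-+}&U_-+V_{--}\end{pmatrix}.$$
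Here $U_-$ is defined in the same way as $U_+$. Each block $V$ has at most $C_0q$ nonzero entries, with at most one in each row and column. By (5.2), these entries are $O(\vartheta)$ in $V_{\pm\mp}$ and $O(\vartheta^2)$ in $V_{\pm\pm}$.

We first show that the reversed network is off resonance. The normalised Fresnel coefficients are symmetric, $\tau_{\bar e\bar f}=\tau_{fe}$ is even, and reversal changes the sign of the term linear in $p$ in (2.4). Hence $U_-(y,p,\lambda)$ is conjugate to $U_+(y,-p,\lambda)^T$. The conjugating matrix is the diagonal matrix of propagation phases of the rays.

Apart from $b\cdot p$, the function (5.3) is even in $p$. The round-trip multiplier of $U_-$ at $(0,p_0,0)$ is therefore $e^{-2ib\cdot p_0}$. By (5.5), (5.7), and the block-inverse formula, every entry of $(I-U_-)^{-1}$ at that point is bounded by
$$C_0\big(1+|1-e^{-2ib\cdot p_0}|^{-1}\big)\le\frac{C_0}{q\rho^2}.\tag{5.8}$$
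All the blocks $V$ vanish at that point. Thus (5.7) and (5.8) give hypothesis (i) of Proposition 2.2, once $\rho$ is fixed.

Eliminating the reversed rays replaces $U_+$ by $U_++\widetilde V$, where
$$\widetilde V=V_{++}+V_{+-}(I-U_--V_{--})^{-1}V_{-+}.$$
By (5.1), $\widetilde V=O(|p-p_0|^2+|\lambda|^2)$, uniformly for $y$ near $0$. So, at $(0,p_0,0)$, the functions $\Theta$ and $\Theta_+$ have the same value, the same first derivatives, and the same derivatives $\partial_y^2$ and $\partial_y\partial_p$. Only $\partial_p^2\Theta$ remains to be estimated.

Set $y=\lambda=0$. For $p$ near $p_0$, (5.1) gives $|\vartheta|\le C_0\varsigma\rho|p-p_0|$. The matrix $\widetilde V$ has at most $C_0q^2$ nonzero entries. By (5.8), each of them is bounded by
$$C_0\varsigma^2q^{-1}|p-p_0|^2+O(|p-p_0|^3).$$
By (5.7), the derivative of the round-trip multiplier with respect to any one entry of $U_+$ is bounded by $C_0$. It follows that
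$$|\partial_p^2\Theta-\partial_p^2\Theta_+|\le C_0q\varsigma^2\qquad\text{at }(0,p_0,0).$$

We now fix $\varsigma$ so that $C_0\varsigma^2\le c_0/2$. This choice does not depend on $\delta$, $\mathfrak p^0$, or $q$, as §4.3 requires. Since $|\mathcal R|=1$ for real arguments, the Hessian of $\Theta$ is real. It satisfies (5.6) with $\frac32c_0$ replaced by $c_0$, uniformly in $k$. Fixing a sufficiently small $\rho$ gives hypothesis (ii), and completes the proof of Proposition 5.1. ∎

## 6 Proofs of Theorem 1.1 and Corollaries 1.2 and 1.3

*Proof of Theorem 1.1.* Let $n_{\mathfrak p}$ and $\Sigma_{\mathfrak p}$ be the coefficient and the corner set of $\Omega_{\mathfrak p}$. For $J\in\mathbb N$, let $\mathcal P_J$ be the set of $\mathfrak p\in\mathcal P$ for which there exist $k>J$ and $u\in H^2(\mathbb R^d)$, with compact support in $B\setminus\Sigma_{\mathfrak p}$, such that
$$\|(\Delta+k^2n_{\mathfrak p})u\|_{L^2}<e^{-\sqrt k/\psi(k)}\|u\|_{L^2}.$$

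*The set $\mathcal P_J$ is open.* For fixed $k$ and $u$, the left-hand side is continuous in $\mathfrak p$ by dominated convergence. The corner set also varies continuously.

*The set $\mathcal P_J$ is dense.* Let $\mathfrak p^0$ have every $a_j/\delta$ rational; such points are dense in $\mathcal P$. Apply Propositions 5.1 and 2.2, with $\overline{\mathcal O}\subset B\setminus\Sigma_{\mathfrak p^0}$. We obtain parameters $\mathfrak p(k)\to\mathfrak p^0$ and quasimodes at frequencies $k'=k+o(1)$ with relative error $e^{-c'\sqrt k}$. The constant $c'$ depends on $\mathfrak p^0$, but $\psi(k')\to\infty$. Therefore $\mathfrak p(k)\in\mathcal P_J$ for all large $k$ in the sequence.

By Baire's theorem, $\bigcap_J\mathcal P_J$ is dense in $\mathcal P$. For any $\mathfrak p$ in this intersection, $\Omega^-:=\Omega_{\mathfrak p}$ has all the stated properties. ∎

*Proof of Corollary 1.2.* Apply Theorem 1.1 with $\psi$ replaced by $\frac12\min\{\psi(k),k^{1/4}\}$. It then suffices to prove the lower bounds up to a fixed power of $k$.

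Fix a ball $B_R$ containing $\overline{\Omega^-}\cup\overline B$. We use the following standard bounds for a homogeneous medium; see [9, Lemmas 4.2 and 4.7 and Corollary 4.3], with equal indices on the two sides. The Newton potentials $\mathcal N_{i/o}:L^2(B_R)\to H^2(B_R)$, the layer potentials $\mathcal H\to L^2(B_R)$, and the Calderón projectors on $\mathcal H$ all have norm $O(k^C)$.

Let $k=k_j$, $u=u_j$, and $f:=(\Delta+k^2n)u$. Define $v:=u+\mathcal N_if$ in $\Omega^-$ and $v:=u+\mathcal N_of$ in $\Omega^+$. Then $v$ solves (1.1) with
$$\mathbf f=\gamma_C(\mathcal N_if-\mathcal N_of),\qquad\|\mathbf f\|_{\mathcal H}\lesssim k^C\|f\|_{L^2}.$$
Its Cauchy traces are $S_{io}\mathbf f$ and $S_{io}\mathbf f-\mathbf f$. Green's representation formula on the two sides of $\Gamma$ gives
$$1=\|u\|_{L^2}\lesssim k^C\big(1+\|S_{io}\|\big)\|f\|_{L^2}.$$
With (1.2), this proves the bound for $S_{io}$.

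By [9, Theorem 1.12(i) and Lemma 3.2],
$$A_{\rm I}^{-1}P_o^-=A_{\rm II}^{-1}P_o^-=S_{io}P_o^-=S_{io}.$$
The other two bounds follow from $\|P_o^-\|\lesssim k^C$. ∎

*Proof of Corollary 1.3.* Let $\epsilon_j$ be the right-hand side of (1.2), and take $V_0=u_j$. Integration by parts gives $\|u_j\|_{H^1}\lesssim k_j$.

The operator $-n^{-1}\Delta$ is self-adjoint and nonnegative on $L^2(n\,dx)$, and $|\cos t\mu-\cos tk|\le t|\mu^2-k^2|/k$ for $\mu\ge0$. The spectral theorem therefore gives
$$\|V(t)-\cos(tk_j)u_j\|_{L^2}\lesssim t\epsilon_j/k_j.$$
Choose $t_j\in(2\pi/k_j)\mathbb Z$ with $1\le t_j\epsilon_j\le2$. Then $\|V(t_j)\|_{L^2(B)}\ge1/2$ for large $j$, while $\log t_j\ge\sqrt{k_j}/\log(2+k_j)$. The proposed estimate would imply
$$1\lesssim k_j^{1-s/2}\big(\log(2+k_j)\big)^s,$$
which fails for large $j$ when $s>2$. ∎

## References

Numbered statements in [9] refer to the arXiv version.

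[1] V. M. Babič and V. S. Buldyrev. *Short-Wavelength Diffraction Theory*. Springer, 1991.

[2] D. Baskin and J. Wunsch. Resolvent estimates and local decay of waves on conic manifolds. *J. Differential Geom.* 95, 2013.

[3] Y. Capdeboscq. On the scattered field generated by a ball inhomogeneity of constant index. *Asymptot. Anal.* 77, 2012.

[4] F. Cardoso and G. Popov. Quasimodes with exponentially small errors associated with elliptic periodic rays. *Asymptot. Anal.* 30, 2002.

[5] S. N. Chandler-Wilde and S. Sadeghi. The cut-off resolvent can grow arbitrarily fast in obstacle scattering. arXiv:2508.16958.

[6] S. N. Chandler-Wilde, E. A. Spence, A. Gibbs, and V. P. Smyshlyaev. High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis. *SIAM J. Math. Anal.* 52, 2020.

[7] F. Gires and P. Tournois. Interféromètre utilisable pour la compression d'impulsions lumineuses modulées en fréquence. *C. R. Acad. Sci. Paris* 258, 1964.

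[8] B. Helffer and J. Sjöstrand. Analyse semi-classique pour l'équation de Harper. *Mém. Soc. Math. France* 34, 1988.

[9] R. Hiptmair, A. Moiola, and E. A. Spence. Spurious quasi-resonances in boundary integral equations for the Helmholtz transmission problem. *SIAM J. Appl. Math.* 82, 2022. arXiv:2109.08530.

[10] D. Jakobson, Y. Safarov, and A. Strohmaier, with an appendix by Y. Colin de Verdière. The semiclassical theory of discontinuous systems and ray-splitting billiards. *Amer. J. Math.* 137, 2015.

[11] T. Kottos and U. Smilansky. Periodic orbit theory and spectral statistics for quantum graphs. *Ann. Physics* 274, 1999.

[12] D. Lafontaine, E. A. Spence, and J. Wunsch. For most frequencies, strong trapping has a weak effect in frequency-domain scattering. *Comm. Pure Appl. Math.* 74, 2021.

[13] A. Moiola and E. A. Spence. Acoustic transmission problems: wavenumber-explicit bounds and resonance-free regions. *Math. Models Methods Appl. Sci.* 29, 2019.

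[14] G. Popov and G. Vodev. Resonances near the real axis for transparent obstacles. *Comm. Math. Phys.* 207, 1999.

[15] J. V. Ralston. On the construction of quasimodes associated with stable periodic orbits. *Comm. Math. Phys.* 51, 1976.

[16] S.-H. Tang and M. Zworski. From quasimodes to resonances. *Math. Res. Lett.* 5, 1998.

[17] J. Wiersig. Hexagonal dielectric resonators and microcrystal lasers. *Phys. Rev. A* 67, 023807, 2003.

[18] A. N. Zemlyakov and A. B. Katok. Topological transitivity of billiards in polygons. *Math. Notes* 18, 1975.
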